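# A Variable-Metric Homotopy Framework for Linear and Composite Quadratic Minimization in Strongly Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that solves linear programs, convex quadratic programs, and monotone linear complementarity problems of dimension $n$ exactly in $n^{O(\log n)}$ arithmetic operations. The bound holds for arbitrary real data and contains no condition number or bit length. On rational data, all intermediate numbers can be kept of polynomial length. The best earlier bounds of this kind known to us are subexponential for randomized algorithms and exponential for deterministic ones. A second variant needs only polynomially many arithmetic operations, together with a Boolean computation that takes polynomial time if $\mathrm P=\mathrm{NP}$. Hence linear programming has algebraic computation trees of polynomial depth, and a negative answer to Smale's ninth problem would imply $\mathrm P\ne\mathrm{NP}$.

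**Keywords:** Variable-metric method; homotopy method; linear programming; composite convex minimization; linear complementarity; strongly polynomial algorithm.

**AMS subject classifications:** 90C05, 90C20, 90C33, 68Q25.

## 1. Introduction

**Problem statement.** We study the composite problem
$$
\min_{x\in\mathbb R^m}\big\{F(x):=f(x)+g(x)\big\},\tag{1}
$$
where $f$ is convex quadratic, possibly linear, and $g$ is polyhedral. The function $g$ is given as $g(x)=\min_y\{\langle a,y\rangle : A_1x+A_2y\ge b\}$. The *dimension* of (1) is the total number of variables and inequalities.

**Motivation.** Tran-Dinh, Liang, and Toh [27] ask when second-order methods admit global complexity bounds, and they obtain such bounds for a homotopy proximal variable-metric scheme. Their estimates depend on the data and on the accuracy. Moreover, for polyhedral $g$, each of their steps is an instance of (1), left to an inner solver.

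The strongest form of their question asks for an exact solution at a cost that depends on the dimension alone.

- *How many arithmetic operations suffice to solve (1) exactly, whatever the data?*

For linear $f$, whether polynomially many suffice is Smale's ninth problem [24]. Traub and Woźniakowski [28] conjectured that they do not. This raises a second question.

- *Can the arithmetic on the real data be the obstruction to a polynomial bound?*

**Examples.** Problem (1) includes the following models.

1. *Linear programs*, including Markov decision processes with arbitrary discount factors.
2. *Regularized regression and classification*, such as the Lasso, the elastic net, and support vector machines.
3. *Proximal-Newton subproblems* for sparse covariance estimation, sparse logistic and Poisson regression, and D-optimal design, as in [27].

**Literature review.** Ellipsoid and interior-point methods solve (1) with a number of operations polynomial in the dimension $n$ and the bit length [15, 17]. For linear programs, the bit length can be replaced by the logarithm of a condition number of the constraint matrix [10, 26, 29].

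Much less is known in terms of $n$ alone. The randomized algorithms of Kalai [16] and of Matoušek, Sharir, and Welzl [21] take $2^{O(\sqrt{n\log n})}$ expected operations. Gärtner [14] obtained subexponential bounds for quadratic problems as well. The deterministic bounds are exponential; see [6].

The usual homotopies do not help. The Lasso path can have exponentially many pieces [20], and central-path methods can need exponentially many steps [2, 3]; see also [30]. Certain strongly polynomial pivoting rules would solve mean-payoff games in polynomial time [1]. We carry techniques in the opposite direction, from games to linear programming.

**Our approach.** We vary a diagonal metric instead of a scalar homotopy parameter. There are three ingredients.

The first is a test that correctly classifies those coordinates of the solution that are dominant in a given metric. It plays the role of the basic procedure in rescaling algorithms [8, 11].

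The second is a rule for choosing the metrics. Algorithm 1 descends from the quasi-polynomial algorithms for parity games [5, 18]. Its pattern of two passes, one pivot call, and a reweighting is, as we recall it, that of a recent algorithm for mean-payoff games [23]. We cite that preprint from memory and claim no credit for the recursion. We prove in full the form needed here, which involves no game or order-preserving map. Our second rule adapts the balanced-query idea of Chen, Li, and Yannakakis [7].

The third ingredient removes the condition number. We learn a short list of numbers whose products approximate the entries of the solutions encountered. We then apply the decomposition of Frank and Tardos [13] to the logarithms of these numbers.

**Our contribution.** We prove the following.

- (a) Problem (1), and every monotone linear complementarity problem, can be solved deterministically in $n^{O(\log n)}$ operations. On rational data, the intermediate numbers have polynomial length.
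- (b) These problems have algebraic computation trees of polynomial depth. If $\mathrm P=\mathrm{NP}$, they have strongly polynomial algorithms. Transfer results of this type were known for real machines without multiplication [12].
- (c) The scaled proximal operator of any polyhedral function can be evaluated exactly at a quasi-polynomial cost that is independent of the metric.

Smaller bounds remain open: we do not obtain an unconditional uniform polynomial algorithm, so Smale's problem is not settled. The constants are large, and we make no claim of practical efficiency.

*Paper organization.* Section 2 fixes the model. Section 3 presents the framework, and Section 4 bounds its iteration-complexity. Section 5 removes the condition number. Section 6 states the main theorem and its applications. The technical proofs are in Appendix A.

## 2. Preliminaries: Computational model and optimality condition

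### 2.1. Basic notation and concepts

We write $[N]=\{1,\dots,N\}$. Logarithms have base $2$, and products and quotients of vectors are entrywise. The symbol $\mathrm{poly}(n)$ denotes a quantity bounded by a fixed polynomial in $n\ge2$. Positive definite and positive semidefinite matrices need not be symmetric.

An *operation* is an addition, subtraction, multiplication, division, or comparison of real numbers [4]. Roots, logarithms, and rounding are not available. This model simulates computations on bit strings with polynomial overhead.

### 2.2. Fundamental assumption and optimality condition

After splitting free variables, (1) takes the form $\min\{\frac12\langle Hv,v\rangle+\langle h,v\rangle: Av\ge b,\ v\ge0\}$. Its optimality condition is the linear complementarity problem
$$
s=Mx+q,\qquad x\ge0,\quad s\ge0,\quad\langle x,s\rangle=0,\tag{2}
$$
with $M=\begin{pmatrix}H&-A^\top\\A&0\end{pmatrix}$ and $q=(h,-b)$. From now on, $M$ is any positive semidefinite $n\times n$ matrix and $N:=2n$. Until Section 6 we impose the following condition.

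**Assumption 1.** The matrix $M$ is positive definite.

Then (2) has a unique solution $z^\star=(x^\star,s^\star)\in\mathbb R^N$; see [9]. We put $\bar z^\star:=(s^\star,x^\star)$.

### 2.3. Monomials

A *data element* is a number that has been computed and stored. Rational constants with $\mathrm{poly}(n)$ bits count as data elements.

A *monomial* is either $0$ or an expression $\pm\prod_j|a_j|^{k_j}$, with $\mathrm{poly}(n)$ nonzero data elements $a_j$ and rational exponents $k_j$ of $\mathrm{poly}(n)$ bits. Monomials are stored formally, so their signs, products, and quotients are available.

**Fact 2.1.** *Two monomials can be compared in $\mathrm{poly}(n)$ operations. A monomial of absolute value at most $2^{\mathrm{poly}(n)}$ can be approximated by a rational number to within $2^{-\mathrm{poly}(n)}$ in $\mathrm{poly}(n)$ operations.*

For the first claim, clear the denominators of the exponents and use repeated squaring. The second follows by bisection.

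## 3. A Conceptual Variable-Metric Homotopy Framework

### 3.1. A local test in a diagonal metric

A positive vector $w\in\mathbb R^N$ defines a diagonal metric. The next lemma, proved in Appendix A.1, classifies the coordinates that dominate in this metric.

**Lemma 3.1.** *Let $q\neq0$, and let $w$ be a vector of $N$ positive monomials. In $\mathrm{poly}(n)$ operations one can compute a set $T(w)\subseteq[N]$ such that*
$$
\frac{z_i^\star}{w_i}\ge\frac1{16}\Big\|\frac{z^\star}{w}\Big\|_\infty\ \Rightarrow\ i\in T(w),
\qquad
\bar z_i^\star w_i\ge\frac1{16}\|\bar z^\star w\|_\infty\ \Rightarrow\ i\notin T(w).
$$

The test does not reveal which coordinates dominate, and its answers on the other coordinates may be wrong. We therefore have to combine its answers over many metrics.

### 3.2. The separation problem

A *profile* is a vector $p\in(\mathbb Z\cup\{-\infty\})^N$ with at least one finite entry. Its *support* is the set of indices of its finite entries. It is *$D$-bounded* if these entries lie in $[-D,D]$. Profiles model the logarithms of $z^\star$ and $\bar z^\star$.

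**Definition 3.2.** An *oracle* is a map $\mathcal O$ from $\mathbb Z^N$ to the subsets of $[N]$. A profile $p$ is

- *primal* if $\arg\max(p-c)\subseteq\mathcal O(c)$ for all $c\in\mathbb Z^N$;
- *dual* if $\arg\max(p+c)\cap\mathcal O(c)=\emptyset$ for all $c\in\mathbb Z^N$.

Given an integer $D\ge2$, the *separation problem* asks for a set $S\subseteq[N]$ that contains the support of every $D$-bounded primal profile and is disjoint from the support of every $D$-bounded dual profile.

### 3.3. The algorithm

The procedure below takes a center $c\in\mathbb Z^N$, a width $d$ that is an integer power of $5$, and positive weights $\alpha,\beta\in\mathbb Q^N$.

---

**Algorithm 1** (*Recursive variable-metric homotopy* $\mathrm{Sep}(c,d,\alpha,\beta)$)

1. If $d\le1$, return $\mathcal O(c)$. If $\alpha_i\beta_i>1$ for all $i$, return $\{i:\alpha_i\le1\}$. Otherwise set $u:=0\in\mathbb Z^N$ and $\delta:=\lceil d/125\rceil$.
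2. **Upward pass.** Compute $S:=\mathrm{Sep}(c+u,\,d/125,\,\frac76\alpha,\,\beta)$. Add $\delta$ to each $u_i$ with $i\in S$ and $u_i<2d$. Repeat until $u$ does not change.
3. **Downward pass.** Compute $S:=\mathrm{Sep}(c+u,\,d/25,\,\alpha,\,\frac76\beta)$. Subtract $\delta$ from each $u_i$ with $i\notin S$ and $u_i>-2d$. Repeat until $u$ does not change.
4. **Pivot call.** Compute $P:=\mathrm{Sep}(c+u,\,d/5,\,\alpha,\,\beta)$.
5. **Reweighting.** Set $(\alpha_i',\beta_i'):=(\alpha_i/2,\,4\beta_i)$ for $i\in P$, and $(\alpha_i',\beta_i'):=(4\alpha_i,\,\beta_i/2)$ for $i\notin P$. Compute $S':=\mathrm{Sep}(c,d,\alpha',\beta')$.
6. Return $\{i:u_i\ge d\}\cup\{i\in S':u_i>-d\}$.

---

A call has to be correct only for profiles whose leading coordinates have total weight at most one. Larger weights therefore make a call easier. Every recursive call except the pivot call increases all the products $\alpha_i\beta_i$.

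## 4. Iteration-complexity analysis

### 4.1. Quasi-polynomial time

Our first bound is proved in Appendix A.2.

**Theorem 4.1.** *Let $d_0$ be the least power of $5$ exceeding $2D$, and let $\alpha_i=\beta_i=1/N$. For every oracle, $\mathrm{Sep}(0,d_0,\alpha,\beta)$ solves the separation problem with $(N\log D)^{O(\log N)}$ queries and bit operations. All queries satisfy $\|c\|_\infty\le25D$.*

### 4.2. Polynomially many queries

Far fewer queries suffice if we spend more effort choosing them. The proof is in Appendix A.3.

**Theorem 4.2.** *For every oracle, the separation problem can be solved with $O(N^2\log D)$ queries, all satisfying $\|c\|_\infty\le3ND$. The queries and the output are computable from the earlier answers in space polynomial in $N$ and $\log D$. If $\mathrm P=\mathrm{NP}$, they are computable in polynomial time.*

### 4.3. Doubly logarithmic dependence on the conditioning

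**Corollary 4.3.** *Let $q\ne0$, and let $\chi$ be the ratio of the largest to the smallest positive entry of $z^\star$. Then (2) can be solved in $(n\log\log(4\chi))^{O(\log n)}$ operations.*

*Proof.* Take $\mathcal O(c):=T(2^c)$, computing $2^c$ by repeated squaring. By Lemma 3.1, $\lfloor\log z^\star\rfloor$ is a primal profile and $\lfloor\log\bar z^\star\rfloor$ is a dual profile. After adding an integer constant, both are $D$-bounded whenever $D\ge1+\log\chi$.

For such $D$, let $S$ solve the separation problem and put $J:=S\cap[n]$. Then $x_i^\star=0$ for $i\notin J$ and $s_i^\star=0$ for $i\in J$. Hence $x_J^\star=-M_{JJ}^{-1}q_J$. We try $D=2,4,8,\dots$ until the resulting point satisfies (2). $\square$

## 5. Removing the condition number

For real data, even $\log\log\chi$ is unbounded. We deal with this by learning the magnitudes that actually occur.

A *dictionary* is a list $(\gamma_1,\dots,\gamma_r)$ of positive data elements. Put $\lambda:=(\log\gamma_1,\dots,\log\gamma_r)$. The dictionary *covers* a number $a>0$ if
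$$
|\log a-\langle k,\lambda\rangle|\le1\quad\text{for some }k\in\{-1,0,1\}^r.
$$
The algorithm never has to test this condition.

### 5.1. Compressing the scales

**Lemma 5.1.** *Let $q\ne0$, and let a dictionary of length $\mathrm{poly}(n)$ with $\gamma_1=4$ be given. In $\mathrm{poly}(n)$ operations one can construct an integer $D\le2^{\mathrm{poly}(n)}$ and an oracle $\mathcal O$ with the following properties.*

- *(a) A query with $\mathrm{poly}(n)$ bits is answered in $\mathrm{poly}(n)$ operations.*
- *(b) Suppose the dictionary covers every positive entry of $z^\star$. Then there are a $D$-bounded primal profile with support $\{i:z_i^\star>0\}$ and a $D$-bounded dual profile with support $\{i:\bar z_i^\star>0\}$.*

The proof is in Appendix A.4.

### 5.2. Short dictionaries suffice

A *basic ratio* is the absolute value of a quotient of two nonzero $n\times n$ minors of $[\,\mathbb I,-M,q\,]$. There may be exponentially many basic ratios. The next lemma, proved in Appendix A.5, shows that few of them can have independent magnitudes.

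**Lemma 5.2.** *Let $a_1,\dots,a_r$ be basic ratios such that no $a_t$ is covered by $(a_1,\dots,a_{t-1})$. Then $r=O(n^2\log n)$.*

### 5.3. Learning the dictionary

Let $I,J\subseteq[n]$ be disjoint, and put $R:=[n]\setminus(I\cup J)$. Subproblem $(I,J)$ is
$$
s=Mx+q,\quad x_I=0,\quad s_J=0,\quad x_R\ge0,\quad s_R\ge0,\quad\langle x_R,s_R\rangle=0 .
$$
Eliminating $x_J$ gives an instance of (2) on $R$ with data
$$
M'=M_{RR}-M_{RJ}M_{JJ}^{-1}M_{JR},\qquad q'=q_R-M_{RJ}M_{JJ}^{-1}q_J.\tag{3}
$$
The Schur complement $M'$ is positive definite, so each subproblem has a unique solution.

We use the branching that underlies Murty's pivoting method [22], and let the separation problem predict the correct branch. The dictionary is global and initially equals $(4)$.

---

**Algorithm 2** (*Branching with a learned dictionary* $\mathrm{Solve}(I,J)$)

1. If $R=\emptyset$, solve the remaining linear system and return $(x,s)$.
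2. Put $e:=\min R$ and form (3). If $q'=0$, put $S:=\emptyset$. Otherwise, apply Lemma 5.1 to (3) and the current dictionary, and let $S$ solve the resulting separation problem.
3. The *first child* is $(I,J\cup\{e\})$ if the coordinate of $x_e$ belongs to $S$, and $(I\cup\{e\},J)$ otherwise. Solve it recursively. If the result has $x_e\ge0$ and $s_e\ge0$, return it.
4. **Mistake.** Solve the other child recursively. Append the positive entries of the resulting $(x_R,s_R)$ to the dictionary, and return $(x,s)$.

---

**Proposition 5.3.** *The call $\mathrm{Solve}(\emptyset,\emptyset)$ returns $z^\star$. The number of recursive calls and the length of the dictionary are both $O(n^4\log n)$.*

The proof is in Appendix A.6.

## 6. The main theorem and applications to composite minimization

We now drop Assumption 1. The following theorem is proved in Appendix A.7.

**Theorem 6.1.** *Let $M\in\mathbb R^{n\times n}$ be positive semidefinite and let $q\in\mathbb R^n$. There are deterministic algorithms that find a solution of (2), or report that none exists, within each of the following bounds.*

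- *(a) The first algorithm uses $n^{O(\log n)}$ operations.*
- *(b) The second uses $\mathrm{poly}(n)$ operations and $\mathrm{poly}(n)$ evaluations of one fixed function on bit strings of length $\mathrm{poly}(n)$. This function is computable in polynomial space, and in polynomial time if $\mathrm P=\mathrm{NP}$.*

*For rational data given by numerators and denominators, both bounds can be attained with all intermediate numbers of length polynomial in the input length.*

**Corollary 6.2.** *The bounds of Theorem 6.1 apply to solving (1) in dimension $n$, including the detection of infeasibility and unboundedness. In particular:*

- *(a) linear and convex quadratic programs can be solved in $n^{O(\log n)}$ operations;*
- *(b) feasibility of $Ax\ge b$ is decided by algebraic computation trees of polynomial depth;*
- *(c) if Smale's ninth problem has a negative answer, then $\mathrm P\ne\mathrm{NP}$.*

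*Proof.* Use the reduction of Section 2.2, first with the zero objective to decide feasibility. A feasible convex quadratic program either has an optimal solution or is unbounded below. For (b), the arguments of the Boolean function are determined by the outcomes of earlier comparisons, so its values can be built into the tree. $\square$

Finally, consider the main step of the homotopy scheme in [27]. For a smooth convex loss $f$ and a symmetric positive definite $H_k$, it reads
$$
x^{k+1}=\arg\min_x\Big\{\big\langle\nabla f(x^k)-(\tfrac1{\tau_{k+1}}-1)\xi^0,\,x\big\rangle+\tfrac12\|x-x^k\|_{H_k}^2+\tfrac1{\tau_{k+1}}g(x)\Big\}.
$$
For polyhedral $g$, this is an instance of (1). It can therefore be computed exactly in $n^{O(\log n)}$ operations, however ill-conditioned $H_k$ is and however small $\tau_{k+1}$ is.

## Appendix A. Proofs of the technical results

### A.1. Proof of Lemma 3.1: The local test

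For $z=(x,s)$ and $z'=(x',s')$, define $[z,z']:=\frac12(\langle x,s'\rangle+\langle x',s\rangle)$. Let
$$
U:=\{(x,Mx+\tau q):x\in\mathbb R^n,\ \tau\in\mathbb R\},\qquad K:=\{z\in U:[z,z]\le0,\ \tau(z)\ge0\}.
$$
Since $q\neq0$, the space $U$ has dimension $n+1$, and $\tau$ is a linear function on it.

The form $[\cdot,\cdot]$ is positive definite on the hyperplane $\tau=0$. It is negative at $x=-tq$, $\tau=1$ for small $t>0$. Its signature on $U$ is therefore $(n,1)$. The set $\{z\in U:[z,z]\le0\}$ consists of two opposite convex cones, on which $\tau$ vanishes only at the origin. The set $K$ is one of these two cones.

*Step 1: Reduction to a distance computation.* Clearly $z^\star\in K$. If $z\in K\setminus\{0\}$, then $\tau=\tau(z)>0$, and positive definiteness of $M$ gives
$$
0\le\langle x/\tau-x^\star,\ s/\tau-s^\star\rangle=[z,z]/\tau^2-\langle\bar z^\star,z\rangle/\tau .
$$
Hence $\langle\bar z^\star,z\rangle\le0$ on $K$.

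Let $Y_i:=\{y\in[0,1]^N:y_i\ge1/16\}$, and let $\Delta_i$ be the $\ell_\infty$-distance between $K/w$ and $Y_i$. Under the first hypothesis of the lemma, a multiple of $z^\star/w$ lies in $Y_i$, so $\Delta_i=0$.

Under the second hypothesis, put $v:=\bar z^\star w/\|\bar z^\star w\|_\infty$. Then $\langle v,\cdot\rangle\ge1/256$ on $Y_i$, while $\langle v,\cdot\rangle\le0$ on $K/w$. Since $\|v\|_1\le N$, we get $\Delta_i\ge1/(256N)$.

It thus suffices to estimate each $\Delta_i$ to within $1/(1000N)$. We put $i$ in $T(w)$ when the estimate is below $1/(512N)$.

*Step 2: A well-conditioned basis.* Start from the basis $z^0,\dots,z^n$ of $U$ consisting of $(0,q)$ and the vectors $(e_j,Me_j)$, where the $e_j$ are the unit vectors. For $j=0,\dots,n$, choose $i_j$ maximizing $|z^j_i|/w_i$. Subtract multiples of $z^j$ from the later vectors so that they vanish at $i_j$.

Put $b^j:=z^j/\|z^j/w\|_\infty$, and let $B$ have columns $b^j/w$. All entries of $B$ lie in $[-1,1]$, and rows $i_0,\dots,i_n$ form a triangular matrix with diagonal entries $\pm1$. Therefore
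$$
2^{-n}\|t\|_\infty\le\|Bt\|_\infty\le(n+1)\|t\|_\infty .
$$
Each $b^j$ is a monomial times a vector of data elements.

*Step 3: Diagonalizing the form.* Initially all $b^j$ are active. The numbers $G_{jk}:=[b^j,b^k]$ are monomials. Let $\eta$ be the largest $|G_{jk}|$ over active indices. It is positive, because the form is nondegenerate on the span of the active vectors.

If some active $j$ has $|G_{jj}|\ge\eta/4$, choose the block $\{j\}$. Otherwise choose a block $\{j,k\}$ with $|G_{jk}|=\eta$. In both cases the inverse of the corresponding block of $G$ has $\ell_\infty$ operator norm at most $4/\eta$.

Subtract from every other active vector its $[\cdot,\cdot]$-orthogonal projection onto the span of the block. The coefficients have absolute value at most $4$. The projection depends only on the span, so each vector remains the same monomial times a vector of data elements. Deactivate the block and repeat. Nondegeneracy on the active span is preserved.

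At the end, treat a block $\{j,k\}$ as follows. Change the sign of $b^k$ if necessary so that $G_{jk}=-\eta$. Replace the two vectors by
$$
b^+:=b^j+b^k,\qquad b^-:=b^j-b^k-\psi b^+,\qquad\psi:=\frac{G_{jj}-G_{kk}}{G_{jj}+G_{kk}-2\eta}.
$$
Then $|\psi|\le1/3$ and $[b^+,b^-]=0$. Also $[b^+,b^+]/\eta\in[-\frac52,-\frac32]$ and $[b^-,b^-]/\eta\in[\frac32,3]$. These two ratios and $\psi$ can be approximated from the bounded monomials $G_{jj}/\eta$ and $G_{kk}/\eta$.

The basis is now orthogonal. Exactly one of its vectors has a negative square; call it $b^0$. The number $\tau(b^0)$ is a monomial or a sum of two monomials, so Fact 2.1 determines its sign. Orient $b^0$ so that $\tau(b^0)>0$. With $B$ now denoting the matrix of the final columns $b^j/w$, we have
$$
K/w=B\,C(\rho),\qquad C(\rho):=\Big\{t:t_0\ge\Big(\sum_{j\ge1}\rho_jt_j^2\Big)^{1/2}\Big\},\qquad\rho_j:=\frac{[b^j,b^j]}{|[b^0,b^0]|}.
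$$

We made $O(n)$ changes of basis, each with norm and inverse norm $O(n)$. Hence
$$
\kappa^{-1}\|t\|_\infty\le\|Bt\|_\infty\le\kappa\|t\|_\infty
$$
for an integer $\kappa=n^{O(n)}$ that depends only on $n$. The entries of $B$ can be approximated by Fact 2.1. Each $\rho_j$ is a monomial times an approximable number in $[1/3,3]$.

*Step 4: Rounding.* Fix a small $\xi=2^{-\mathrm{poly}(n)}$. Compute a rational matrix $B'$ within $\xi$ of $B$ entrywise. Compute rational numbers $\rho_j'$ within $\xi^2/2$ of the projection of $\rho_j$ onto $[\xi^2,\xi^{-2}]$.

For each $j$, either $|\rho_j-\rho_j'|\le2\xi^2$, or both numbers are at least $\xi^{-2}/2$. Take $t$ in one of the cones $C(\rho)$, $C(\rho')$. Set its coordinates of the second kind to zero and increase $t_0$ by $\sqrt{2n}\,\xi\|t\|_\infty$. The result lies in the other cone and is within $2\sqrt n\,\xi\|t\|_\infty$ of $t$.

Since $\Delta_i\le1$, the distance $\Delta_i$ is attained at a point $Bt$ with $\|t\|_\infty\le2\kappa$. It follows that $\Delta_i$ differs by $O(n\kappa^2\xi)$ from
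$$
\min\big\{\|B't-y\|_\infty:\ t\in C(\rho'),\ \|t\|_\infty\le3\kappa,\ y\in Y_i\big\}.
$$
This convex program has rational data of $\mathrm{poly}(n)$ bits. Its feasible set contains a known ball of radius $2^{-\mathrm{poly}(n)}$ and lies in a ball of radius $2^{\mathrm{poly}(n)}$. The ellipsoid method approximates its value to within $\xi$ in $\mathrm{poly}(n)$ bit operations [15, Chapter 4]. Taking $\xi$ small enough finishes the proof. $\square$

**Remark A.1.** Each data vector in Steps 2 and 3 arises from the initial basis by at most two projections, each given by Cramer's rule. Thus all data elements used there are quotients of integer polynomials in $(M,q)$, with degree $\mathrm{poly}(n)$ and coefficients of $\mathrm{poly}(n)$ bits. This remains true when the test is applied to (3).

### A.2. Proof of Theorem 4.1: Quasi-polynomial separation

For a profile $v$, put $\mathrm{Top}_d(v):=\{i:v_i>\max v-d\}$. Write $\alpha(A):=\sum_{i\in A}\alpha_i$, and similarly for $\beta$.

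*Step 1: Counting the calls.* In each call, all products $\alpha_i\beta_i$ are equal. Their value starts at $N^{-2}$ and grows by a factor of at least $7/6$ in every non-pivot call. So a chain of nested calls contains at most $k=O(\log N)$ non-pivot calls. It contains at most $j=\log_5d_0$ pivot calls.

The step $\delta$ divides $2d$, and $d/\delta\le125$. Hence $\|u\|_\infty\le2d$ throughout, and a call makes at most $750N+3$ non-pivot calls. The total number of calls is at most
$$
\sum_{i=0}^{k}(750N+3)^i(j+1)^{i+1}=(N\log D)^{O(\log N)}.
$$
The center moves only when the width shrinks by a factor of at least $5$. All centers therefore satisfy $\|c\|_\infty\le\frac52d_0\le25D$.

*Step 2: The invariant.* We show by induction on the recursion tree that the output $S$ of $\mathrm{Sep}(c,d,\alpha,\beta)$ has two properties.

- **(P)** If $p$ is primal and $\alpha(\mathrm{Top}_{5d}(p-c))\le1$, then $\mathrm{Top}_d(p-c)\subseteq S$.
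- **(D)** If $p$ is dual and $\beta(\mathrm{Top}_{5d}(p+c))\le1$, then $\mathrm{Top}_d(p+c)\cap S=\emptyset$.

At the root the weight conditions always hold, and $\mathrm{Top}_{d_0}(p)$ is the whole support of any $D$-bounded $p$. So the invariant proves the theorem.

If $d\le1$, then $\mathrm{Top}_d=\arg\max$, and Definition 3.2 gives both properties. Suppose all $\alpha_i\beta_i>1$. An index in (P) has $\alpha_i\le1$. An index in (D) has $\beta_i\le1$, and hence $\alpha_i>1$. Both base cases are therefore correct.

For the inductive step we use two observations. First,
$$
\mathrm{Top}_{5d'}(v\pm u)\subseteq\mathrm{Top}_{5d}(v)\qquad\text{if }d'\le d/5\text{ and }\|u\|_\infty\le2d.\tag{4}
$$
So the hypothesis of (P) passes to every call in lines 2–4 that keeps $\alpha$. The hypothesis of (D) passes to every such call that keeps $\beta$. Second, by integrality,
$$
i\notin\mathrm{Top}_{d'}(v)\ \text{ and }\ d'\ge d/125\quad\Longrightarrow\quad v_i\le\max v-\delta.\tag{5}
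$$
Let $u^1$ and $u^2$ be the values of $u$ after the upward and the downward pass.

*Step 3: Primal profiles.* Let $p$ satisfy the hypothesis of (P). Put $v:=p-c-\max(p-c)$, $A:=\mathrm{Top}_{5d}(v)$, and $\mu(u):=\max(v-u)$. Since $u^1\ge0$, we have $\mu(u^1)\le0$. Let $H:=\mathrm{Top}_{d/25}(v-u^1)$, which is contained in $A$ by (4).

In the downward pass, (4) and induction show that no coordinate in $\mathrm{Top}_{d/25}(v-u)$ is moved. By (5), no other coordinate of $v-u$ can rise above the maximum. Hence
$$
\mu(u^2)=\mu(u^1)\le0,\qquad H\subseteq\mathrm{Top}_{d/25}(v-u^2).
$$
Fix $i\in\mathrm{Top}_d(v)$. Then $u_i^2\ge v_i-\mu(u^2)>-d$. There are two cases.

- *Case $\alpha(H)\le6/7$.* Property (P) applies to the last call of the upward pass. So a maximizer $j$ of $v-u^1$ belongs to the output of that call. It was not moved, so $u_j^1=2d$ and $\mu(u^2)\le-2d$. Hence $u_i^2>d$, and $i$ is returned.
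- *Case $\alpha(H)>6/7$.* Property (P) for the pivot call gives $H\subseteq P$. Thus $\alpha(A\setminus P)<1/7$, and
$$
\alpha'(A)=\tfrac12\alpha(A)+\tfrac72\alpha(A\setminus P)\le1 .
$$
Property (P) for the call in line 5 gives $i\in S'$. Since $u_i^2>-d$, the index $i$ is returned.

*Step 4: Dual profiles.* Let $p$ satisfy the hypothesis of (D). Put $v:=p+c-\max(p+c)$, $A:=\mathrm{Top}_{5d}(v)$, and $\nu(u):=\max(v+u)$.

In the upward pass, no coordinate in $\mathrm{Top}_{d/125}(v+u)$ is moved, by (4) and induction. By (5), $\nu(u^1)=0$. The downward pass only decreases $u$, so $\nu(u^2)\le0$.

Fix $i\in\mathrm{Top}_d(v)$. Then $u_i^2\le\nu(u^2)-v_i<d$. Let $H:=\mathrm{Top}_{d/5}(v+u^2)\subseteq A$.

- *Case $\beta(H)\le6/7$.* Property (D) applies to the last call of the downward pass. So a maximizer $j$ of $v+u^2$ lies outside the output of that call. It was not moved, so $u_j^2=-2d$ and $\nu(u^2)\le-2d$. Hence $u_i^2<-d$, and $i$ is not returned.
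- *Case $\beta(H)>6/7$.* Property (D) for the pivot call gives $H\cap P=\emptyset$. Thus $\beta'(A)=\frac12\beta(A)+\frac72\beta(A\cap P)\le1$, and so $i\notin S'$. Since $u_i^2<d$, the index $i$ is not returned. $\square$

### A.3. Proof of Theorem 4.2: Polynomially many queries

We decide separately for each $e\in[N]$ whether to put $e$ in $S$. Let $\mathcal P$ and $\mathcal Q$ both start as the set of $D$-bounded profiles whose support contains $e$. This set has at most $(2D+2)^N$ elements.

After a query $c$ with answer $A$, keep only the $p\in\mathcal P$ with $\arg\max(p-c)\subseteq A$. Keep only the $p\in\mathcal Q$ with $\arg\max(p+c)\cap A=\emptyset$. Stop when one of the two sets is empty, and put $e\in S$ exactly when $\mathcal P\ne\emptyset$. This is correct, since primal profiles never leave $\mathcal P$ and dual profiles never leave $\mathcal Q$.

While both sets are nonempty, consider the uniform averages
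$$
\Phi(c):=\mathbb E_{p\in\mathcal P}\max(p-c)+\mathbb E_{p\in\mathcal Q}\max(p+c).
$$
Coordinate $e$ shows that $\Phi\ge-2D$. On $\mathbb Z^N$, the values of $\Phi$ are integer multiples of $1/(|\mathcal P||\mathcal Q|)$. So $\Phi$ has a minimizer $c\in\mathbb Z^N$.

For any $A\subseteq[N]$, let $a$ and $b$ be the fractions of $\mathcal P$ and $\mathcal Q$ that would survive the answer $A$. By integrality,
$$
0\le\Phi(c+\mathbf 1_A)-\Phi(c)=-a+(1-b).
$$
Thus $ab\le1/4$, whatever the answer is.

Shrink every gap larger than $2D+1$ between consecutive sorted entries of $c$ to $2D+1$, and translate $c$ so that its least entry is zero. This changes none of the argmax sets. We may therefore take $\|c\|_\infty\le3ND$. Since $|\mathcal P||\mathcal Q|$ drops by a constant factor with each query, $O(N\log D)$ queries suffice for each $e$.

A suitable $c$ can be found by enumeration in polynomial space. Now suppose that $\mathrm P=\mathrm{NP}$. Membership in $\mathcal P$ and $\mathcal Q$ can be checked in polynomial time from the earlier answers, so emptiness can be decided in polynomial time.

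Stockmeyer [25] showed that the number of witnesses of a polynomial-time predicate can be approximated within a factor $1.01$ in deterministic polynomial time with a $\Sigma_2^p$ oracle. Under our assumption no oracle is needed. Hence $ab$ can be estimated within a factor $1.1$ in polynomial time.

Consider the condition that this estimate is at most $1/3$ for every $A$. It is a coNP condition on $c$, it holds for the point constructed above, and it implies $ab\le1/2$. A point satisfying it can therefore be found in polynomial time. We use this rule for choosing queries whether or not $\mathrm P=\mathrm{NP}$, since it also runs in polynomial space. $\square$

### A.4. Proof of Lemma 5.1: Compression of the scales

If $\sigma$ is a linear form in $\lambda$ with rational coefficients of $\mathrm{poly}(n)$ bits, then $2^\sigma$ is a monomial. By Fact 2.1, such forms can be compared with each other and with rational constants. Bounded ratios of such forms can then be approximated by bisection. No logarithm is ever evaluated.

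*Step 1: The Frank–Tardos decomposition.* We use the following result [19, Proposition 1.39]. Given $y'\in\mathbb Q^r$ and a rational $\zeta\in(0,1)$, one can find in polynomial time an integer $1\le t\le t_{\max}:=2^{r^2}\zeta^{-r}$ and a vector $v\in\mathbb Z^r$ with $\|ty'-v\|_\infty\le\zeta$.

Put $\zeta:=1/(4r(N+1))$ and $\lambda^0:=\lambda$. While $\|\lambda^{l-1}\|_1>1$, let $y:=\lambda^{l-1}/\|\lambda^{l-1}\|_\infty$. Apply the result above to a rational $y'$ within $\zeta/t_{\max}$ of $y$. This gives $t$ and $v^l$ with $\|ty-v^l\|_\infty\le2\zeta<1$. Set
$$
\sigma_l:=\|\lambda^{l-1}\|_\infty/t,\qquad\lambda^l:=\lambda^{l-1}-\sigma_lv^l .
$$
Then $\|\lambda^l\|_\infty\le2\zeta\sigma_l$.

Whenever $y_j\in\{0,\pm1\}$, we have $v_j^l=ty_j$. Hence $\|v^l\|_\infty=t$, and $\lambda^l$ has fewer nonzero entries than $\lambda^{l-1}$. The process stops after $\ell\le r$ rounds, and $\ell\ge1$ because $\lambda_1=2$.

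Each entry of $\lambda^l$, and each $\sigma_l$, is a rational linear form in $\lambda$. A round multiplies the common denominator by $t$ and at most doubles the largest sum of absolute coefficients. So all coefficients have $\mathrm{poly}(n)$ bits.

With $m_l:=\|v^l\|_1$ and $Q_l:=2(N+1)m_l$, we obtain
$$
\Big\|\lambda-\sum_{l=1}^{\ell}\sigma_lv^l\Big\|_1\le1,\qquad Q_l\sigma_l\le2(N+1)r\|\lambda^{l-1}\|_\infty\le\sigma_{l-1}\quad(l\ge2).\tag{6}
$$

*Step 2: A monotone change of scale.* Put $W_\ell:=1$ and $W_{l-1}:=Q_lW_l$. Every integer $a$ has a unique expansion $a=\sum_la_lW_l$ with $a_1\in\mathbb Z$ and digits $0\le a_l<Q_l$ for $l\ge2$. Define
$$
\varphi(a):=\sum_la_l\sigma_l .
$$
By (6), $\sum_{l'>l}(Q_{l'}-1)\sigma_{l'}<\sigma_l$. Hence $\varphi$ is strictly increasing. Set $D:=2\sum_lm_lW_l\le2^{\mathrm{poly}(n)}$.

*Step 3: The oracle.* Given $c\in\mathbb Z^N$, we find an integer $\theta$ such that, for all $i$ and all $l\ge2$, digit $l$ of $c_i+\theta$ lies in $[m_l,\,Q_l-1-m_l]$.

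Treat $l=\ell,\ell-1,\dots,2$ in turn. Adding $tW_l$ shifts digit $l$ by $t$ modulo $Q_l$ and leaves the less significant digits unchanged. For each $i$, the forbidden values of $t$ form a cyclic interval of $2m_l$ residues. This interval contains exactly one of the $N+1$ candidates $0,2m_l,\dots,2Nm_l$. So some candidate works for all $i$.

Define $w_i:=2^{\varphi(c_i+\theta)}$ and $\mathcal O(c):=T(w)$. Lemma 3.1 gives (a).

*Step 4: The profiles.* For each $j$ with $z_j^\star>0$, choose $k^j\in\{-1,0,1\}^r$ with $|\log z_j^\star-\langle k^j,\lambda\rangle|\le1$. Put
$$
p_j:=\sum_l\langle k^j,v^l\rangle W_l,\qquad\hat p_j:=\sum_l\langle k^j,v^l\rangle\sigma_l .
$$
Put $p_j:=-\infty$ when $z_j^\star=0$. Then $p$ is $D$-bounded, and $|\hat p_j-\log z_j^\star|\le2$ by (6).

Since $|\langle k^j,v^l\rangle|\le m_l$, adding $\pm p_j$ to $c_i+\theta$ causes no carry. Hence, for all $i$ and all $j$ in the support,
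$$
\varphi(c_i+\theta\pm p_j)=\log w_i\pm\hat p_j.\tag{7}
$$

Suppose $i$ maximizes $p-c$. By (7) and the monotonicity of $\varphi$, it maximizes $\hat p-\log w$ over the support. Therefore $z_i^\star/w_i\ge2^{-4}\|z^\star/w\|_\infty$, and $i\in\mathcal O(c)$. So $p$ is primal.

Let $\bar p$ be $p$ with its two halves exchanged. If $i$ maximizes $\bar p+c$, then (7) with the plus sign gives $\bar z_i^\star w_i\ge2^{-4}\|\bar z^\star w\|_\infty$. Hence $i\notin\mathcal O(c)$, and $\bar p$ is dual. $\square$

### A.5. Proof of Lemma 5.2: The length of a dictionary

Write $a_t=|P_t/R_t|$, where $P_t$ and $R_t$ are minors. We regard them as integer polynomials in the $n^2+n$ entries of $(M,q)$. Each has degree at most $n$ and sum of absolute coefficients at most $n!$. For $X\subseteq[r]$, define
$$
F_X:=\prod_{t\in X}P_t\prod_{t\notin X}R_t .
$$
At the given data, all $F_X$ are nonzero. For $X\ne X'$, apply the hypothesis to the largest index in their symmetric difference. It shows that $|F_X|$ and $|F_{X'}|$ differ by a factor greater than $2$.

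The polynomials $F_X$ have degree at most $rn$, so they lie in a space of dimension at most $\Delta:=(rn+1)^{n^2+n}$. Each has sum of absolute coefficients at most $A:=(n!)^r$. By Cramer's rule and Hadamard's inequality, any $\Delta+1$ of them satisfy a nontrivial linear relation with integer coefficients of absolute value at most $A^\Delta$.

Let $b:=\lceil\log(2\Delta A^\Delta)\rceil$, and suppose that $2^r>\Delta b$. Sort the values $|F_X|$ and select positions $1,1+b,\dots,1+\Delta b$. Consecutive selected values differ by a factor greater than $2\Delta A^\Delta$. In the relation among the selected polynomials, the one of largest value with a nonzero coefficient then outweighs all the other terms together. This is a contradiction.

Therefore $2^r\le\Delta b=O(\Delta^2rn\log n)$. Taking logarithms gives $r=O(n^2\log(rn))$, and hence $r=O(n^2\log n)$. $\square$

### A.6. Proof of Proposition 5.3: The number of mistakes

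*Correctness.* The solution of subproblem $(I,J)$ has $x_e=0$ or $s_e=0$, so it solves at least one child. Conversely, a solution of a child with $x_e,s_e\ge0$ solves the parent. By uniqueness, lines 3 and 4 return the solution of the parent.

Every returned vector was computed in line 1, as a basic solution of $s-Mx=q$. Its positive entries are therefore basic ratios.

*Mistakes.* Suppose that, in line 2, the dictionary covers every positive entry of the solution $(x_R,s_R)$ of (3). By Lemma 5.1, the coordinate of $x_e$ lies in $S$ if $x_e>0$, and outside $S$ if $s_e>0$. If $x_e=s_e=0$, which includes the case $q'=0$, both children have the parent's solution. In each case no mistake occurs. So at a mistake, some appended entry was not covered when line 2 ran.

Call a mistake *minimal* if no mistake occurs in any call nested inside it. In such a call, the dictionary does not change between line 2 and the final append. Distinct minimal mistakes occupy disjoint time intervals.

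Choose one uncovered entry from each minimal mistake, in chronological order. This sequence satisfies the hypothesis of Lemma 5.2. Hence there are $O(n^2\log n)$ minimal mistakes.

Every mistake is minimal or is an ancestor of a minimal one, and the recursion has depth $n$. So there are $O(n^3\log n)$ mistakes. Each adds one leaf to the recursion tree and at most $n$ entries to the dictionary. Both bounds follow. $\square$

### A.7. Proof of Theorem 6.1: Total complexity

*Step 1: Positive definite matrices.* Run Algorithm 2. By Proposition 5.3 and Lemma 5.1, it solves $\mathrm{poly}(n)$ separation problems. Each has $\log D\le\mathrm{poly}(n)$ and an oracle of cost $\mathrm{poly}(n)$. Theorem 4.1 gives (a), and Theorem 4.2 gives (b).

*Step 2: Positive semidefinite matrices.* For $\varepsilon>0$, let $(x(\varepsilon),s(\varepsilon))$ solve (2) with the matrix $M+\varepsilon\mathbb I$. If the original problem has a solution $(x^\circ,s^\circ)$, then
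$$
0\le\langle x(\varepsilon)-x^\circ,\ s(\varepsilon)-\varepsilon x(\varepsilon)-s^\circ\rangle\le-\varepsilon\langle x(\varepsilon)-x^\circ,\ x(\varepsilon)\rangle .
$$
Hence $\|x(\varepsilon)\|_2\le\|x^\circ\|_2$. Conversely, any finite limit of $x(\varepsilon)$ as $\varepsilon\downarrow0$ solves the original problem. It is therefore enough to find $x(\varepsilon)$, for small $\varepsilon$, as a rational function.

We simulate Step 1 with $\varepsilon$ as a symbol, giving each test the outcome it has for all sufficiently small $\varepsilon>0$. The data enter only through arithmetic on data elements, tests of their signs, and comparisons of monomials.

By Remark A.1, the data elements are rational functions of $\varepsilon$ of degree $\mathrm{poly}(n)$. We store them in lowest terms. Arithmetic and sign tests then cost $\mathrm{poly}(n)$ operations each.

A comparison of monomials reduces to comparing $\prod_ja_j(\varepsilon)^{k_j}$ with $1$. Here the $k_j$ are integers, and $a_j(\varepsilon)=c_j\varepsilon^{o_j}(1+O(\varepsilon))$ with $c_j>0$. We decide it without expanding the product.

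- If $\sum_jk_jo_j\ne0$, the sign of this sum decides.
- Otherwise, if $\prod_jc_j^{k_j}\ne1$, this number decides.
- Otherwise the product tends to $1$. The sign of its logarithmic derivative $\sum_jk_ja_j'/a_j$ decides, and this is a rational function of degree $\mathrm{poly}(n)$.

Every finite initial part of the simulation agrees with the actual run for all small $\varepsilon$. The simulation therefore stops within the bound of Step 1, up to a factor $\mathrm{poly}(n)$, and returns $x(\varepsilon)$.

*Step 3: Rational data.* Clear denominators, so that $M$ and $q$ are integral. Put $Z:=2+\sum_{i,j}|M_{ij}|+\sum_i|q_i|$ and $\varepsilon_0:=1/(n!\,Z^n)$.

Each $n\times n$ minor of $[\,\mathbb I,-M-\varepsilon\mathbb I,q\,]$ is an integer polynomial in $\varepsilon$ with sum of absolute coefficients at most $1/\varepsilon_0$. Unless it vanishes identically, it has no root in $(0,\varepsilon_0]$. So a complementary basis that is feasible at $\varepsilon_0$ stays feasible on $(0,\varepsilon_0]$. From such a basis we obtain $x(\varepsilon)$ by Cramer's rule and interpolation.

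It remains to solve the positive definite integral instance $(M/\varepsilon_0+\mathbb I,\ q/\varepsilon_0)$ with short numbers. We may assume $q\neq0$. Compute an integer $\Lambda\ge2$ of polynomial length that bounds all its minors.

Fix a power of two $E=2^{\mathrm{poly}(n)}$ with the following property. In every comparison of monomials made by Algorithm 2, once denominators are cleared, the absolute exponents sum to at most $E$. Starting from $2$, square repeatedly until the result exceeds $\Lambda$ or $\log E$ squarings have been made.

- *The result does not exceed $\Lambda$.* Then $E\le\log\Lambda$, and we run Algorithm 2. Its data elements have polynomial length by Remark A.1. The powers formed in comparisons are longer by a factor of at most $E$, so they also have polynomial length.
- *The result exceeds $\Lambda$.* Then we have found $D$ with $\log\Lambda<D\le\min\{E,\,2\log\Lambda\}$. The positive entries of $z^\star$ lie in $[1/\Lambda,\Lambda]$. The profiles in the proof of Corollary 4.3 are therefore $D$-bounded, and one separation problem for $\mathcal O(c)=T(2^c)$ gives the solution. Here $\log D\le\mathrm{poly}(n)$, so Theorems 4.1 and 4.2 give the required operation counts. The weights $2^{c_i}$ have $O(ND)$ bits, so all monomials in the local test are rational numbers of polynomial length and can be evaluated directly.

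In both cases all intermediate numbers have polynomial length. $\square$

## References

1. X. Allamigeon, P. Benchimol, S. Gaubert, and M. Joswig, *Combinatorial simplex algorithms can solve mean payoff games*, SIAM J. Optim., 24 (2014).
2. X. Allamigeon, P. Benchimol, S. Gaubert, and M. Joswig, *Log-barrier interior point methods are not strongly polynomial*, SIAM J. Appl. Algebra Geom., 2 (2018).
3. X. Allamigeon, S. Gaubert, and N. Vandame, *No self-concordant barrier interior point method is strongly polynomial*, STOC, 2022.
4. L. Blum, M. Shub, and S. Smale, *On a theory of computation and complexity over the real numbers*, Bull. Amer. Math. Soc., 21 (1989).
5. C. S. Calude, S. Jain, B. Khoussainov, W. Li, and F. Stephan, *Deciding parity games in quasipolynomial time*, STOC, 2017.
6. T. M. Chan, *Improved deterministic algorithms for linear programming in low dimensions*, ACM Trans. Algorithms, 14 (2018).
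7. X. Chen, Y. Li, and M. Yannakakis, *Computing a fixed point of contraction maps in polynomial queries*, STOC, 2024.
8. S. Chubanov, *A polynomial projection algorithm for linear feasibility problems*, Math. Program., 153 (2015).
9. R. W. Cottle, J.-S. Pang, and R. E. Stone, *The Linear Complementarity Problem*, Academic Press, 1992.
10. D. Dadush, S. Huiberts, B. Natura, and L. A. Végh, *A scaling-invariant algorithm for linear programming whose running time depends only on the constraint matrix*, STOC, 2020.
11. D. Dadush, L. A. Végh, and G. Zambelli, *Rescaling algorithms for conic feasibility*, Math. Oper. Res., 45 (2020).
12. H. Fournier and P. Koiran, *Lower bounds are not easier over the reals: inside PH*, ICALP, 2000.
13. A. Frank and É. Tardos, *An application of simultaneous Diophantine approximation in combinatorial optimization*, Combinatorica, 7 (1987).
14. B. Gärtner, *A subexponential algorithm for abstract optimization problems*, SIAM J. Comput., 24 (1995).
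15. M. Grötschel, L. Lovász, and A. Schrijver, *Geometric Algorithms and Combinatorial Optimization*, Springer, 1988.
16. G. Kalai, *A subexponential randomized simplex algorithm*, STOC, 1992.
17. M. Kojima, S. Mizuno, and A. Yoshise, *A polynomial-time algorithm for a class of linear complementarity problems*, Math. Program., 44 (1989).
18. K. Lehtinen, P. Parys, S. Schewe, and D. Wojtczak, *A recursive approach to solving parity games in quasipolynomial time*, Log. Methods Comput. Sci., 18 (2022).
19. A. K. Lenstra, H. W. Lenstra, and L. Lovász, *Factoring polynomials with rational coefficients*, Math. Ann., 261 (1982).
20. J. Mairal and B. Yu, *Complexity analysis of the Lasso regularization path*, ICML, 2012.
21. J. Matoušek, M. Sharir, and E. Welzl, *A subexponential bound for linear programming*, Algorithmica, 16 (1996).
22. K. G. Murty, *Note on a Bard-type scheme for solving the complementarity problem*, Opsearch, 11 (1974).
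23. OpenAI, *Deterministic quasi-polynomial-time mean-payoff games*, preprint, 2026 (cited from memory).
24. S. Smale, *Mathematical problems for the next century*, Math. Intelligencer, 20 (1998).
25. L. Stockmeyer, *On approximation algorithms for #P*, SIAM J. Comput., 14 (1985).
26. É. Tardos, *A strongly polynomial algorithm to solve combinatorial linear programs*, Oper. Res., 34 (1986).
27. Q. Tran-Dinh, L. Liang, and K.-C. Toh, *A new homotopy proximal variable-metric framework for composite convex minimization*, arXiv:1812.05243, 2018.
28. J. F. Traub and H. Woźniakowski, *Complexity of linear programming*, Oper. Res. Lett., 1 (1982).
29. S. A. Vavasis and Y. Ye, *A primal-dual interior point method whose running time depends only on the constraint matrix*, Math. Program., 74 (1996).
30. *Markov decision processes have exponential straight line complexity*, arXiv:2612.34243, 2026.
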